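\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}
\newenvironment{proof}[1][Proof]{\begin{trivlist}\item[]{\it #1.}}
{\hfill$\square$\end{trivlist}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\dist}{\operatorname{dist}}

\title{Smallest uniqueness sets\\ for entire and meromorphic functions
\footnote{{\bf Mathematics Subject Classification:} 30D35, 32H30, 14P10.
{\bf Key words:} uniqueness set, unique range set, value distribution,
semi-algebraic set.}}
\author{Claude}
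\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For almost every finite set $E\subset\C$ with at least seven points, two
non-constant meromorphic functions with $f^{-1}(E)=g^{-1}(E)$ are equal. For
entire functions five points suffice, and four of them can be prescribed.
Multiplicities are not counted. Neither number can be lowered, even if they are.
\end{abstract}

\section{Introduction}

Consider a class of meromorphic functions on $\C$. We say that $E\subset\C$ is
a {\it uniqueness set} for this class when each non-constant member $f$ is
determined by the set $f^{-1}(E)$. If we only ask that $f$ be determined by
$f^{-1}(E)$ together with the multiplicities, we get the weaker notion of
{\it unique range set}. For entire or meromorphic functions, a M\"obius symmetry
of $E$ destroys both properties, so very small sets have neither.

\begin{question}
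How few points can a uniqueness set, or a unique range set, for entire or for
meromorphic functions have?
\end{question}

For polynomials, uniqueness sets were studied by Ostrovskii, Pakovitch and
Zaidenberg \cite{OPZ}, by Dinh \cite{Dinh}, who characterized the compact ones
of positive capacity, and by Pakovich \cite{Pakovich}. For transcendental
functions the problem comes from Nevanlinna's five value theorem and from the
work of Gross and Yang \cite{Gross,GrossYang}. The smallest unique range sets
known so far have 7 points for entire functions (see \cite{LiYang} and
\cite[Chapter 10]{YangYi}) and 11 points for meromorphic functions (Frank and
Reinders \cite{FR}). When multiplicities are ignored, examples with 10 and 17
points respectively are given in \cite{Bartels,Fujimoto}, and the second number
was reduced to 15 in \cite{Chakraborty}. The lower bounds recorded in
\cite{YangYi} are 5 and 6. These examples are zero sets of polynomials with very
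few critical points, which suggests a second question.

\begin{question}
For which $n$ is a set of $n$ points chosen at random a uniqueness set?
\end{question}

The two questions turn out to have the same answer. Below, ``almost every''
refers to Lebesgue measure.

\begin{theorem}\label{main}
\begin{enumerate}
\item Let $E_0\subset\C$ be any finite set with at least four points. For almost
every $a\in\C$, the set $E_0\cup\{a\}$ is a uniqueness set for entire functions.
\item Let $n\geq7$. For almost every $(a_1,\dots,a_n)\in\C^n$, the set
$\{a_1,\dots,a_n\}$ is a uniqueness set for meromorphic functions.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{sharp}
The least cardinality of a uniqueness set is $5$ for entire functions and $7$
for meromorphic functions. The least cardinalities of unique range sets are also
$5$ and $7$.
\end{corollary}

No growth condition is imposed on the functions. Let $p$ be the binary form with
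zero set $E$. Two functions sharing $E$ with multiplicities define an entire
curve in the surface $p(x_0,x_1)=p(x_2,x_3)$ of $\P^3$; this is the point of
view of Shiffman \cite{Shiffman}. When multiplicities are ignored that
translation is lost, and we work directly with the curve $(f,g)$ in
$\P^1\times\P^1$.

Here is the idea of the proof, in the meromorphic case. Suppose for a moment
that $f\neq g$ share $E$ and depend smoothly on $a_1$, with derivatives $\dot f$,
$\dot g$. Put $q=p/(x-a_1)$. Then
$$\left(\frac{f'\dot g-g'\dot f}{q(f)\,q(g)}\right)^2p(f)\,p(g)$$
is a non-zero holomorphic section of the pull-back of
$\mathcal O(6-n,6-n)$. For $n\geq7$ this is impossible if $\dot f$ and $\dot g$
grow slowly. For algebraic curves, this is the variational argument of Clemens,
Xu and Voisin \cite{Clemens,Xu,Voisin}. A transcendental pair, however, need not
depend even continuously on $a_1$.

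In Section 2 we show that $g$, as a function of $f$, satisfies an algebraic
differential equation. We use a count of jet differentials in the manner of
Green--Griffiths and Demailly \cite{GG,Demailly}. The germ of the curve therefore
depends on a fixed number of parameters. Section 3 contains two quantitative
Sard lemmas of Yomdin's type \cite{YC}. The first has a polynomial loss and
requires a fixed number of parameters. The second has an exponential loss and
allows many parameters. In Section 4 the second lemma is used to control the
places where $f$ or $g$ varies on an extremely small scale. Section 5 is the main
step. We approximate a large disc of the curve by an algebraic curve, as in
\cite{BP}, and we deform the latter by means of the first lemma. This produces a
substitute for $f'\dot g-g'\dot f$ with polynomial bounds. In Section 6 the
maximum principle gives the contradiction.

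Guo, Hou and Xie \cite{GHX} recently proved sharp hyperbolicity theorems for
almost every hypersurface of large dimension. They too vary an equation without
asking the entire curves to vary smoothly. Their results are not used here.

\section{A differential equation}

From now on $E=\{a_1,\dots,a_n\}$ has $n$ distinct points and
$a:=(a_1,\dots,a_n)$. We treat two cases together: the {\it entire case}, where
$n\geq5$ and $\varepsilon:=1$, and the {\it meromorphic case}, where $n\geq7$ and
$\varepsilon:=2$. A {\it pair} consists of two non-constant functions $f,g$,
entire or meromorphic according to the case, with $f^{-1}(E)=g^{-1}(E)$. We write
$T(r)$ for the sum of their spherical characteristics. For Nevanlinna theory we
refer to \cite{Hayman}.

In a differential polynomial, $x^{(j)}$ and $y^{(j)}$ have degree $1$ and weight
$j$, for $j\geq0$. Given an integer $b$, let $\A$ be the space of differential
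polynomials $A(x)$ of degree at most $b$. In the meromorphic case we also require
that $x^bA(1/x)$ be a differential polynomial.

\begin{lemma}\label{jets}
There are positive integers $b,h$ with $b\leq(\varepsilon+1/4)h$ and a non-zero
$\Phi(x,y)\in\A\otimes\A$ with the following property. If $f,g$ are holomorphic
germs at a point where both take values in $E$, then $\Phi(f,g)$ vanishes there
to order at least $h$.
\end{lemma}

\begin{proof}
A {\it word} is a monomial $m(x)$ in $x',x'',\dots$, and its {\it length} $\ell$
is its degree. We use the Riemann--Roch inequality on $\P^1$: a vector bundle
given by a triangular transition matrix with diagonal entries $\pm u^{d_i}$ has
at least $\sum(d_i+1)$ independent sections.

The part $\A_w$ of weight $w$ of $\A$ satisfies
\begin{equation}\label{ambient}
\dim\A_w\geq\sum(b+1-\varepsilon\ell),
\end{equation}
the sum being over the words of weight $w$. This is clear for $\varepsilon=1$.
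For $\varepsilon=2$, note that $x^bm(1/x)$ equals $\pm x^{b-2\ell}m(x)$ plus
multiples of longer words, and apply the Riemann--Roch inequality. The bound on
the degree is then automatic.

We next count the conditions at one point of $E\times E$, which we translate to
$(0,0)$. Call a differential polynomial {\it good} if it becomes divisible by
$x^h$ after the substitution $y=xu$, and by $y^h$ after the substitution $x=yv$.
A good polynomial has the required vanishing, since one of $g/f$, $f/g$ is
holomorphic. Fix a weight $w$ and a degree $e$. Consider the couples of words
$(m,m')$ of total weight $w$, with lengths $\ell,\ell'$ and $\ell\leq e-h$. For
$y=xu$ and $v=1/u$ we have
$$y^{e-\ell}m(y)m'(v)=\pm u^{e-2\ell'}x^{e-\ell}m(x)m'(u)+\cdots,$$
where the omitted terms involve couples of the same kind with larger $\ell'$.
These formulas define a vector bundle on $\P^1$. A section of it is a
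differential polynomial in $x,y$ divided by a power of $x$, and also one divided
by a power of $y$. So it is a differential polynomial, and it is good. Thus the
good polynomials of weight $w$ and degree $e$ form a space of dimension at least
$\sum_{\ell\leq e-h}(e-2\ell'+1)$.

Put $\beta(t):=t(t+1)/2$ and let $M$ be large. Among the polynomials of weight
$w$ and degree at most $M$, the good ones have codimension at most
$$\sum\big[\beta(M+1-\ell-\ell')-\beta(M+1-2\ell')+\beta(h+\ell-2\ell')\big],$$
the sum being over all couples of weight $w$. Since $\beta$ is convex and the
set of couples is symmetric, the first two terms together contribute at most $0$.
So the points of $E\times E$ impose at most
\begin{equation}\label{conditions}
n^2\sum(h+\ell-2\ell')^2
\end{equation}
linear conditions in weight $w$.

Finally, choose two words independently at random, a word of weight $w$ having
probability proportional to $e^{-\theta w}$. The exponents in a word are
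independent geometric variables. So for small $\theta>0$ the mean
$\bar\ell$ and the variance of its length satisfy
$$\bar\ell=\sum_{j\geq1}\frac1{e^{j\theta}-1}\geq\frac{\log(1/\theta)}{2\theta},
\qquad
\operatorname{Var}\ell=\sum_{j\geq1}\frac1{4\sinh^2(j\theta/2)}\leq\frac2{\theta^2}.$$
Take $h:=\lceil\bar\ell\rceil$ and $b:=\lfloor(\varepsilon+1/4)h\rfloor$.
Multiply by $e^{-\theta w}$, sum over $w$ and normalize. By (\ref{ambient}), the
dimensions of the spaces $(\A\otimes\A)_w$ give at least
$(b+1-\varepsilon\bar\ell)^2\geq\bar\ell^2/16$. The numbers (\ref{conditions})
give at most $n^2(1+10\theta^{-2})$. For small $\theta$ the first quantity is
larger. Hence, in some weight, the dimension exceeds the number of conditions.
\end{proof}

\begin{proposition}\label{ode}
Let $(f,g)$ be a pair, and put $y_0:=g$, $y_{j+1}:=y_j'/f'$. There are $k\geq1$
and polynomials $V_0,V_1$ such that $V_0(f,y_0,\dots,y_{k-1})\not\equiv0$ and
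\begin{equation}\label{eqode}
y_k=(V_1/V_0)(f,y_0,\dots,y_{k-1}).
\end{equation}
\end{proposition}

\begin{proof}
Let $\overline N(r)$ be the counting function of the set $f^{-1}(E)$. Suppose
that $\Phi(f,g)\not\equiv0$. The definition of $\A$ and the lemma on the
logarithmic derivative give $T(r,\Phi(f,g))\leq(b+o(1))T(r)$, hence
$\overline N(r)\leq(\varepsilon+1/4+o(1))T(r)$, outside a set of finite length.
The second main theorem, applied to $f$ and to $g$, gives
$2\overline N(r)\geq(n-\varepsilon-o(1))T(r)$. This is a contradiction in both
cases. So $\Phi$ vanishes on every pair, in particular on
$(f\circ\phi,g\circ\phi)$ for every non-constant polynomial $\phi$.

By the chain rule, passing from the variables $x^{(j)},y^{(j)}$ to the variables
$x^{(j)},d^jy/dx^j$ is a birational change. So $\Phi$ is a non-zero polynomial in
the latter. Over a point where $f$ and $g$ are holomorphic and $f'\neq0$, the
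derivatives of $f\circ\phi$ can be prescribed freely. It follows that
$f,y_0,y_1,\dots$ satisfy a non-trivial polynomial relation. Choose one of least
order, and then of least degree. Differentiating it gives (\ref{eqode}).
\end{proof}

\section{Semi-algebraic families}

We need quantifier elimination over $\R$ with bounds; see \cite{Renegar} or
\cite[Theorem 14.16]{BPR}. Consider a prenex formula with $k$ variables and
$\omega$ blocks of quantifiers, involving at most $K\geq2$ polynomials of degree
at most $K$ with arbitrary real coefficients. It is equivalent to a formula
without quantifiers involving at most $K'$ polynomials of degree at most $K'$,
where $K'=K^{(ck)^{\omega+1}}$ and $c$ is an absolute constant.

Suppose that such a formula defines the graph of a real function $\eta$ on a
subset of $\R$. Then $\eta$ is $C^1$ outside a finite set, and its graph lies in
a curve of degree at most $K'^2$. So for every Borel function $\chi\geq0$,
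\begin{equation}\label{variation}
\int\chi(\eta(s))\,|\eta'(s)|\,ds\leq K'^2\int_\R\chi.
\end{equation}

Let $e_1,\dots,e_n$ be the standard basis of $\C^n$. A Borel subset of $\C^n$ has
{\it $i$-width at most $\delta$} if it meets every real line parallel to $e_i$ in
a set of length at most $\delta$. Subsets of Borel sets of $i$-width $0$ are
called {\it $i$-negligible}. They have measure zero. If a sequence of sets has
summable $i$-widths, the points lying in infinitely many of them form an
$i$-negligible set.

\begin{lemma}\label{sard1}
Fix $n$, $l$ and $i$. There is a constant $C$ with the following property. Let
$\mathcal F$ be a family of at most $K$ complex-valued polynomials of degree at
most $K$, $K\geq2$, in the real and imaginary parts of
$(a,w,x)\in\C^n\times\C^l\times\C^2$. Let $a$ lie outside a certain set of
$i$-width at most $K^{-2}$. Then for every $w$ there is $\dot w$ such that for
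every $x$ there is $\dot x$ with
$$|dG_{(a,w,x)}(e_i,\dot w,\dot x)|\leq K^C\big(|G(a,w,x)|+e^{-K}\big)$$
for all $G\in\mathcal F$ satisfying $|G(a,w,x)|\leq e^K$.
\end{lemma}

\begin{proof}
Replace $K^C$ by $\Lambda$. The points $a$ where the conclusion fails form a
semi-algebraic set. Fix a line $a+\R e_i$, and let $B$ be the set of $s\in\R$
such that it fails at $a+se_i$. For $s\in B$ choose a vector $w(s)$ for which no
$\dot w$ works. Then choose $x(s)$ for which, with $\dot w:=w'(s)$, no $\dot x$
works. We make both choices by the standard definable choice function
\cite[Chapter 6, (1.2)]{vdD}, which is given by a fixed first order formula. They
are defined and $C^1$ on $B$ minus a finite set.

Let $\eta$ be the real or the imaginary part of $G(a+se_i,w(s),x(s))$, with
$G\in\mathcal F$. Its graph is defined by a formula with a bounded number of
variables and $O(K)$ polynomials of degree $O(K)$. By (\ref{variation}),
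$$\int_{\{|\eta|\leq e^K\}}\frac{|\eta'|}{|\eta|+e^{-K}}\,ds\leq K^{C'},$$
where $C'$ depends only on $l$. For almost every $s\in B$, one of these at most
$2K$ integrands exceeds $\Lambda/2$. So $B$ has length at most
$4K^{C'+1}/\Lambda$.
\end{proof}

\begin{lemma}\label{sard2}
Let $m$ be large and let $G:\C^n\times\C^m\to\C^m$ be a holomorphic polynomial
map of degree at most $m$. Let $a$ lie outside a certain set of $i$-width at most
$e^{-m^5}$. Then, whenever $G(a,x)=0$ and $\|x\|\leq e^m$, the equation
$dG_{(a,x)}(e_i,\dot x)=0$ has a solution with $\|\dot x\|\leq e^{2m^5}$.
\end{lemma}

\begin{proof}
Put $\Lambda:=e^{2m^5}$. The exceptional set is again semi-algebraic. If the
conclusion fails at $a+se_i$, then by separation of convex sets there are
$\delta>0$, $x$ and a covector $\lambda$ such that, at $(a+se_i,x)$,
$$G=0,\quad\|x\|\leq e^m,\quad\|\lambda\|=1,\quad
|\lambda(\partial G/\partial a_i)|^2\geq\Lambda^2\|\lambda\circ d_xG\|^2+\delta.$$
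Fix $\delta$ and let $B_\delta$ be the set of such $s$. For $s\in B_\delta$ the
solutions form a compact set. Let $(x(s),\lambda(s))$ be its least element in the
lexicographic order of the real coordinates. The graph of each real coordinate of
$x(s)$ is defined by a formula with two blocks of quantifiers, $O(m)$ variables
and $O(m)$ polynomials of degree $O(m)$. By (\ref{variation}),
$\int_{B_\delta}\|x'\|\leq e^{m^5}$. On the other hand, differentiating
$G(a+se_i,x(s))=0$ shows that $\|x'\|>\Lambda$. So $B_\delta$ has length at most
$e^{-m^5}$. It remains to let $\delta$ decrease to $0$.
\end{proof}

\section{Estimates on large discs}

Write $\Delta_r:=\{|z|<r\}$ and $\Delta:=\Delta_1$. We begin with a standard
estimate, in which $c$ is an absolute constant.

\begin{lemma}\label{jensen}
Let $N\geq4$, and let $v:\Delta\to\C^d$ be holomorphic, with $d\leq A$. Assume
that $\|v\|\leq e^A$ on $\Delta$ and $\|v\|\geq e^{-A}$ at some point of
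$\Delta_{1/2}$. There is a set $Y$ of at most $cdAN$ points such that
$$\|v(z)\|\geq t^{cAN},\qquad\|v'(z)\|\leq cAN\,t^{-1}\|v(z)\|$$
whenever $|z|\leq1-1/N$ and $0<t\leq\min(\dist(z,Y),1/N)$. For $d=1$, one can
take for $Y$ the zeros of $v$ in $|z|\leq1-1/(2N)$, counted with multiplicity.
\end{lemma}

\begin{proof}
After a unitary change, all coordinates of $v$ are equal at the given point. So
it suffices to treat $d=1$. Jensen's formula bounds the number of zeros. Write
$v=e^ABv_1$, where $B$ is the Blaschke product of $Y$. Each factor of $B$ has
modulus at least $t/2$ and logarithmic derivative at most $2/t$. The function
$-\log|v_1|$ is non-negative and harmonic on $\Delta_{1-1/(2N)}$. By Harnack's
inequality, for $|z|\leq1-1/N$ it is at most $cAN$ and its gradient is at most
$cAN^2$.
\end{proof}

Call a pair $(f^o,g^o)$ {\it normalized} if $f^o\neq g^o$, if $f^o$ is
transcendental, and if both functions are holomorphic for $|z|\leq2$. Fix such a
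pair. By Borel's growth lemma there are arbitrarily large $r_0$ with
$T(r_0+3/T(r_0))\leq2T(r_0)$. For these radii put
$$R:=r_0+\frac1{T(r_0)},\quad N:=\lceil r_0T(r_0)\rceil^3,\quad
f(z):=f^o(Rz),\quad g(z):=g^o(Rz).$$
All estimates below are for large $N$ in this sequence. The letters $c$ and $C$
denote constants independent of $N$, which may change from line to line, and
$\asymp$ means equality up to such constant factors. We have $R\leq N$ and
$(1-3/N)R\geq r_0$. Since $f^o$ is transcendental,
\begin{equation}\label{growth}
T\big((1-3/N)R\big)/\log N\longrightarrow\infty.
\end{equation}

Write $f=f_1/f_0$ and $g=g_1/g_0$, where $\ff=(f_0,f_1)$ and $\bg=(g_0,g_1)$ are
holomorphic and non-vanishing on $\Delta$, and
$$\|\ff(0)\|=\|\bg(0)\|=1,\qquad\|\ff\|,\ \|\ff'\|,\ \|\bg\|,\ \|\bg'\|\leq e^N.$$
In the entire case we take $f_0$ and $g_0$ constant, and the bounds follow from
Poisson's inequality. In the meromorphic case we take reduced representations of
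$f^o$ and $g^o$ whose norms are constant on the circle of radius $r_0+3/T(r_0)$.
Put $H:=\|\ff\|\,\|\bg\|$. The mean of $\log H$ on $|z|=r$ is $T(rR)$. In the
entire case $H$ is bounded below, but in the meromorphic case it has no lower
bound in terms of $N$.

Let $[\cdot,\cdot]$ be the chordal distance, so that $[f,g]=|\ff\wedge\bg|/H$,
and let $f^\#:=|f'|/(1+|f|^2)$. Put $p(x_0,x_1):=\prod(x_1-a_jx_0)$ and
$$\sigma:=\big([f,E]\,[g,E]\big)^{1/2}\asymp|p(\ff)p(\bg)|^{1/2}H^{-n/2},$$
$$u:=f_0\,g_0\,p(\ff)\,p(\bg)\,(\ff\wedge\bg)\,(\ff\wedge\ff').$$
In the disc $|z|\leq1-1/(2N)$, let $Z$ be the set $f^{-1}(E)=g^{-1}(E)$, and let
$Z^*\supset Z$ be the zero set of $u$. Harnack's inequality gives
\begin{equation}\label{base}
|f_0|,\ |g_0|\geq e^{-3N}\quad\mbox{on }\Delta_{1/R}.
\end{equation}
Hence Lemma \ref{jensen} applies, with $A=cN$, to $u$ and to each of its factors,
including the linear factors of $p(\ff)$ and $p(\bg)$. In particular $Z^*$ has at
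most $cN^2$ points, counted with multiplicity. So, for any centre, every interval
of radii of length $t$ contains a radius whose circle stays at distance at least
$t/N^3$ from $Z^*$.

The next proposition will compensate for the smallness of $H$.

\begin{proposition}\label{schwarz}
In the meromorphic case, let $a$ lie outside a certain union of $i$-negligible
sets, $1\leq i\leq n$. For every normalized pair there is an integer $C_0\geq1$
such that, on $\Delta_{1-2/N}\setminus Z$,
$$\sigma\,[f,g]\left(\frac{f^\#}{[f,E]}+\frac{g^\#}{[g,E]}\right)
\leq e^{N^{C_0}}H^{1/2}.$$
\end{proposition}

\begin{proof}
For $b\in Z$, let $f(b)=a_{j(b)}$ with multiplicity $\mu_b$ and $g(b)=a_{k(b)}$
with multiplicity $\mu'_b$. We call $(\dot f,\dot g)$ a {\it variation with
velocity} $\dot a\in\C^n$ if $f_0^2\dot f$ and $g_0^2\dot g$ are holomorphic and
bounded by $e^{N^C}$ on $\Delta$, and if for each $b\in Z$ there is
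$\dot b\in\C$ with
\begin{equation}\label{congruence}
\begin{split}
\dot f&=\dot a_{j(b)}-\dot b\,f'+O\big((z-b)^{\mu_b}\big),\\
\dot g&=\dot a_{k(b)}-\dot b\,g'+O\big((z-b)^{\mu'_b}\big).
\end{split}
\end{equation}

{\bf 1.} {\it There is a variation with velocity $e_i$, for each $i$.} Let
$\phi_0,\phi_1,\gamma_0,\gamma_1$ be the remainders of $f_0,f_1,g_0,g_1$ modulo
the polynomial $\prod_{b\in Z}(z-b)^{\mu_b+\mu'_b}$. Hermite's integral formula on
$|z|=1-1/(4N)$ bounds their coefficients by $e^{N^3}$. Consider the equations
$$(\phi_1-a_{j(b)}\phi_0)^{(e)}(b)=0\quad(e<\mu_b),\qquad
(\gamma_1-a_{k(b)}\gamma_0)^{(e)}(b)=0\quad(e<\mu'_b),$$
where the unknowns are the points $b$ and the coefficients. After adding dummy
equations and unknowns, this is a system as in Lemma \ref{sard2} with $m=N^4$. It
depends only on the list of the numbers $j(b),k(b),\mu_b,\mu'_b$. There are at
most $e^m$ lists with $\sum(\mu_b+\mu'_b)\leq N^3$, and $\sum_me^{m-m^5}<\infty$.
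So, for $a$ outside an $i$-negligible set and $N$ large, the lemma applies to all
these systems. It gives numbers $\dot b$ and polynomials
$\dot\phi_0,\dot\phi_1,\dot\gamma_0,\dot\gamma_1$, with coefficients bounded by
$e^{N^C}$, such that for $\dot a=e_i$
$$\dot\phi_1-a_{j(b)}\dot\phi_0-\dot a_{j(b)}f_0+\dot b\,(f_1-a_{j(b)}f_0)'
=O\big((z-b)^{\mu_b}\big),$$
and similarly for $g$. Then $\dot f:=(\dot\phi_1-f\dot\phi_0)/f_0$ and
$\dot g:=(\dot\gamma_1-g\dot\gamma_0)/g_0$ satisfy (\ref{congruence}).

{\bf 2.} Consider a variation whose velocity is a multiple of $e_i$, possibly
zero. Put $q_i:=p/(x_1-a_ix_0)$ and
$$\psi:=\frac{f_0^2g_0^2\,(f'\dot g-g'\dot f)}{q_i(\ff)\,q_i(\bg)}.$$
By (\ref{congruence}),
$$f'\dot g-g'\dot f=\dot a_{k(b)}f'-\dot a_{j(b)}g'
+O\big((z-b)^{\mu_b+\mu'_b-1}\big).$$
Whether none, one or both of $j(b),k(b)$ equal $i$, the pole of $\psi$ at $b$ is
thus at most simple. So $\psi^2p(\ff)p(\bg)$ is holomorphic on
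$\Delta_{1-1/(2N)}$. It is bounded by $e^{N^C}$ on a circle of radius between
$1-2/N$ and $1-1/N$ staying at distance $N^{-4}$ from $Z^*$, hence inside this
circle. Let $v(x):=(x-a_j)(x-a_k)$, with $i,j,k$ distinct. The quotient of $q_i$
by the homogenization of $v$ is a form of degree $n-3$. Since $n\geq7$ and
$H\leq e^{2N}$, we get
\begin{equation}\label{one}
\sigma\left|\frac{f'\dot g-g'\dot f}{v(f)\,v(g)}\right|
\leq c\,|\psi|\,|p(\ff)p(\bg)|^{1/2}H^{n/2-3}\leq e^{N^C}H^{1/2}.
\end{equation}

{\bf 3.} The couple $(v(f),v(g))$ is a variation with velocity
$(v(a_1),\dots,v(a_n))$; take $\dot b=0$. By the first step, it is a sum of
variations whose velocities are multiples of vectors $e_i$ with $i\neq j,k$.
Summing (\ref{one}) gives
\begin{equation}\label{two}
\sigma\left|\frac{f'}{v(f)}-\frac{g'}{v(g)}\right|\leq e^{N^C}H^{1/2}.
\end{equation}
Let $v$ run over all $\binom n2$ choices. The vector $\alpha:=(f'/v(f))_v$ has
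norm $\asymp f^\#/[f,E]$. It lies on the line $\iota(f)$, where
$\iota(x):=[\,p(1,x)/v(x)\,]_v$. The same holds for $\beta:=(g'/v(g))_v$ and $g$.
The polynomials $p(1,x)/v(x)$ span all polynomials of degree at most $n-2$, so
$\iota$ embeds $\P^1$ in a projective space. Therefore
$[f,g](\|\alpha\|+\|\beta\|)\leq c\|\alpha-\beta\|$, and (\ref{two}) ends the proof.
\end{proof}

\section{A variation with polynomial bounds}

The variations of Section 4 are too large to contradict (\ref{growth}). We now
use the differential equation to do better. Put $\dot a:=e_1$.

\begin{proposition}\label{field}
In both cases, let $a$ lie outside a certain $1$-negligible set. For every
normalized pair there is $C_1$ with the following property. For large $N$ and
every integer $P\geq N^3$, there is a function $\nu$, holomorphic near
$\overline\Delta_{1-2/N}$, such that at each point of this closed disc where
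$|u|\geq e^{-P}$ we can write
$$\nu=f_0^2g_0^2\,(f'\dot y-g'\dot x)$$
with numbers $\dot x,\dot y$ satisfying, for all $j$,
\begin{equation}\label{log}
\left|\frac{\dot x-\dot a_j}{f-a_j}\right|\leq P^{C_1},\qquad
\left|\frac{\dot y-\dot a_j}{g-a_j}\right|\leq P^{C_1},\qquad
\left|\frac{\dot x-\dot y}{f-g}\right|\leq P^{C_1}.
\end{equation}
\end{proposition}

\begin{proof}
A countable union of $1$-negligible sets is $1$-negligible. So we may restrict
ourselves to pairs for which the order $k$ and the degrees of $V_0,V_1$ in
(\ref{eqode}) are given. Constants in this proof do not depend on $P$. Put
$$D:=P^8,\qquad\tau:=e^{-P^4},\qquad\rho:=e^{-P^2}.$$

{\bf 1.} {\it The auxiliary polynomial.} Fix $\zeta\in\Delta$ at which $(f^o)'$
and the denominator in (\ref{eqode}) do not vanish. Near $\zeta$ we have
$g^o=\varphi(f^o)$, where $\varphi$ is a germ at $x_*:=f^o(\zeta)$. Let $w\in\C^l$
list the coefficients of $V_0$ and $V_1$, the values of
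$f^o,y_0,\dots,y_{k-1},1/V_0$ at $\zeta$, and one further coordinate $w_0$. The
number $l$ is fixed. By (\ref{eqode}), $d/dx$ acts as a polynomial vector field
on the variables $x,y_0,\dots,y_{k-1},1/V_0$. So $\varphi^{(j)}(x_*)$ is a
universal polynomial in $w$ of degree at most $c(j+1)$.

We look for a polynomial $Q(x,y)\neq0$, of degree at most $D$ in each variable,
such that $Q(x,\varphi(x))$ vanishes to order $D^2$ at $x_*$. These are $D^2$
linear equations in $(D+1)^2$ unknowns. Their matrix $M(w)$ has entries of degree
at most $cD^2$. Expand the adjugate of $tI+M^*M$ in powers of $t$. Its first
non-zero coefficient is a positive multiple of the orthogonal projection onto
$\ker M$. Multiply each column of each coefficient by $w_0$, and read it as a
polynomial in $x,y$. We obtain a universal list of at most $(D+1)^4$ polynomials,
whose coefficients have degree at most $cD^4$ in $w,\bar w$. At our point $w$,
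with a suitable $w_0$, one of them is a solution $Q$ whose largest coefficient
has modulus $1$.

Apply Lemma \ref{sard1}, with $i=1$ and $K=P^{50}$, to the family consisting of
$x-a_j$, $y-a_j$, $x-y$ and the images of all the polynomials of the list under
$\tau^e\partial_y^e$, $0\leq e\leq D$. This family does not depend on the pair.
Outside a $1$-negligible set of $a$, the conclusion of the lemma holds for all
large $P$. Let $\dot w$ be the vector it attaches to $w$. Put
$$\Gamma:=(Q,\ \tau\partial_yQ,\ \dots,\ \tau^D\partial_y^DQ),$$
and let $\dot\Gamma$ be the derivative of $\Gamma$ in the direction $\dot w$. It
is a vector of holomorphic polynomials in $x,y$. We need no bound on its size.

{\bf 2.} {\it The vector $\Gamma$ varies much faster across the curve than along
it.} The vectors
$$\bG:=(f_0g_0)^D\Gamma(f,g),\quad\bA:=(f_0g_0)^D\dot\Gamma(f,g),\quad
\bB:=(f_0g_0)^D\partial_y\Gamma(f,g)$$
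are holomorphic on $\Delta$. If $\bG=(G_0,\dots,G_D)$, then
$\bB=\tau^{-1}(G_1,\dots,G_D,0)$. Clearly $\|\bG\|\leq e^{3DN}$.

Write $Q=\sum Q_j(x)y^j$. As $f^o(\Delta)$ contains a disc, we have
$|Q_j(f^o)|\geq e^{-cD}$ for some $j$ at some point of $\Delta$. Since $g^o$ is
bounded on $\Delta$, Taylor's formula in $y$ gives
$|\partial_y^eQ(f^o,g^o)|\geq e^{-cD}$ at that point, for some $e$. By
(\ref{base}), $\|\bG\|\geq e^{-2DP^4}$ somewhere in $\Delta_{1/R}$.

Apply Lemma \ref{jensen} to $\bG$ with $A=2DP^4$, and add $Z^*$ to the resulting
set. We get a set $Y$ of at most $P^{21}$ points. On
$$\Omega:=\{|z|\leq1-1/N,\ \dist(z,Y)\geq\rho\}$$
we have
$$|u|\geq e^{-P^3},\qquad\|\bG\|\geq e^{-P^{15}},\qquad
\|\bG'\|\leq e^{2P^2}\|\bG\|.$$
The logarithmic derivatives of $f_0$ and $g_0$ are at most $cN^2/\rho$ there, so
also $\|(\Gamma(f,g))'\|\leq e^{3P^2}\|\Gamma(f,g)\|$. On the other hand, $G_0$
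vanishes to order $D^2$ at $\zeta/R$. The Schwarz lemma gives
$|G_0|\leq\exp(3DN-D^2/(3N))$ on $\Omega$, which is much smaller than
$e^{-P^{15}}$. Hence, on $\Omega$,
\begin{equation}\label{across}
\|\bB\|\geq\|\bG\|/(2\tau),\qquad\|\bB'\|\leq2e^{2P^2}\|\bB\|.
\end{equation}

{\bf 3.} {\it The normal velocity is almost holomorphic.} For $z\in\Omega$, let
$(\dot x,\dot y)$ be given by Lemma \ref{sard1} at the point $(f(z),g(z))$. By the
lower bound for $u$, the numbers $|f-a_j|$, $|g-a_j|$, $|f-g|$, $|f'|$ lie between
$e^{-cP^3}$ and $e^{cP^3}$. Moreover $\|\Gamma(f,g)\|$ lies between $e^{-P^{16}}$
and $e^{P^{16}}$. So the restriction and the term $e^{-K}$ in the lemma play no
role. We obtain (\ref{log}), and
$$\|\dot\Gamma+\dot x\,\partial_x\Gamma+\dot y\,\partial_y\Gamma\|\leq P^C\|\Gamma\|
\quad\mbox{at }(f(z),g(z)).$$
Put $\eta:=\dot y-\dot x\,g'/f'$. Then
$\dot x\,\partial_x\Gamma+\dot y\,\partial_y\Gamma
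=\eta\,\partial_y\Gamma+(\dot x/f')\,(\Gamma(f,g))'$. By (\ref{across}),
$$\|\bA+\eta\bB\|\leq e^{cP^3}\|\bG\|\leq e^{-P^4/2}\|\bB\|.$$
The smooth function $\tilde\eta:=-\langle\bA,\bB\rangle/\|\bB\|^2$ minimizes
$\|\bA+\tilde\eta\bB\|$ at each point. So it satisfies the same inequality, and
$|\tilde\eta-\eta|\leq e^{-P^4/2}$. Moreover,
$$\left|\frac{\partial\tilde\eta}{\partial\bar z}\right|
=\frac{|\langle\bA+\tilde\eta\bB,\bB'\rangle|}{\|\bB\|^2}\leq e^{-P^4/3}.$$
Put $\tilde\nu:=g_0^2\,(\ff\wedge\ff')\,\tilde\eta$. On $\Omega$ we have
$|\partial\tilde\nu/\partial\bar z|\leq e^{-P^3}$, and $\tilde\nu$ differs by at
most $e^{-P^3}$ from
$$f_0^2g_0^2(f'\dot y-g'\dot x)
=(\ff\wedge\ff')\,g_0^2\dot y-(\bg\wedge\bg')\,f_0^2\dot x.$$
By (\ref{log}), the last expression is at most $P^Ce^{4N}$ in modulus. So
$|\tilde\nu|\leq e^P$.

{\bf 4.} {\it Conclusion.} Choose a circle in $\Omega$, centred at $0$, of radius
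between $1-3/(2N)$ and $1-1/N$. Let $\nu$ be the Cauchy integral of $\tilde\nu$
over this circle. Then $|\nu'|\leq e^{2P}$ on $\Delta_{1-7/(4N)}$. Apply the
Cauchy--Pompeiu formula to the part of $\Omega$ inside the circle. Its inner
boundary has length at most $2\pi P^{21}\rho$. So at points inside the circle at
distance at least $2\sqrt\rho$ from $Y$,
$$|\nu-\tilde\nu|\leq P^{21}e^P\sqrt\rho+2e^{-P^3}\leq e^{-P^2/3}.$$
Now let $|z|\leq1-2/N$ and $|u(z)|\geq e^{-P}$. There is such a point $z'$ with
$|z-z'|\leq e^{-P^2/3}$. We use at $z$ the numbers $\dot x,\dot y$ attached to
$z'$. On the segment from $z$ to $z'$, all factors of $u$ lie between $e^{-cP}$
and $e^{cP}$ in modulus. So $f,g,f',g'$ change by at most $e^{-P^2/4}$. The desired
identity therefore holds at $z$ up to an error which can be removed by changing
$\dot y$ by at most $e^{-P^2/5}$. The bounds (\ref{log}) persist after increasing
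$C_1$ by $1$.
\end{proof}

\section{Proofs of the main results and remarks}

\begin{proposition}\label{omit}
Let $a$ lie outside the exceptional set of Proposition \ref{field} and, in the
meromorphic case, outside that of Proposition \ref{schwarz}. If two distinct
functions form a pair, then both omit the value $a_1$.
\end{proposition}

\begin{proof}
Suppose that the first function takes the value $a_1$ at $z_0$. Composing both
with $z_0+\delta(e^z-1)$, for a small $\delta>0$, we get a normalized pair with
$f^o(0)=a_1$. We use the notation of Section 4. Put $L:=N^{C_0+5}$ and $P:=L^3$,
where $C_0:=1$ in the entire case. Let $\nu$ be given by Proposition \ref{field}.

Let $E':=\{a_2,\dots,a_n\}$ in the meromorphic case and
$E':=\{a_2,\dots,a_n,\infty\}$ in the entire case. Let $q$ be a binary form with
simple zeros at the points of $E'$, and put $\kappa:=\#E'-n/2-49/20$. Our
assumptions on $n$ give $\kappa>0$. So the function
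$$U:=\frac{|\nu|\;|p(\ff)p(\bg)|^{1/2}\;|\ff\wedge\bg|^{2/5}\;H^\kappa}
{|q(\ff)\,q(\bg)|}$$
has a subharmonic logarithm outside $Z$. We have
\begin{equation}\label{U}
U\asymp X\,[f,g]^{2/5}H^{-1/20},\qquad\mbox{where}\quad
X:=\frac{|\nu|\,\sigma}{H^2\,[f,E']\,[g,E']}.
\end{equation}

Choose $r\in[1-3/N,1-2/N]$ such that the circle $|z|=r$ stays at distance
$N^{-4}$ from $Z^*$. Call $b\in Z\cap\Delta_r$ {\it deep} if $H(b)\leq e^{-L}$.
There are no deep points in the entire case. Put $\rho_b:=e^{-L}$ if $b$ is deep
and $\rho_b:=e^{-L^2}$ otherwise. Let $D_b$ be a closed disc centred at $b$, of
radius between $\rho_b$ and $2\rho_b$, whose boundary stays at distance
$\rho_b/N^3$ from $Z^*$. By Lemma \ref{jensen}, $|u|\geq e^{-P}$ on all these
circles. So (\ref{log}) holds on them. It implies
$|\dot x|/(1+|f|^2)\leq P^C[f,E']$, and likewise for $\dot y$. Hence
\begin{equation}\label{X}
X\leq P^C\sigma\lambda,\qquad\mbox{where}\quad
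\lambda:=\frac{f^\#}{[f,E']}+\frac{g^\#}{[g,E']}.
\end{equation}
The quantity $f^\#/[f,E']$ is comparable to the largest difference between the
logarithmic derivatives of two linear factors of $q(\ff)$. These factors vanish
only on $f^{-1}(E)$. So Lemma \ref{jensen} gives
\begin{equation}\label{lambda}
\lambda\leq cN^3/\dist(z,Z).
\end{equation}

{\it The outer circle.} By (\ref{U}), (\ref{X}) and (\ref{lambda}), we have
$U\leq N^CH^{-1/20}$ for $|z|=r$.

{\it Circles around points that are not deep.} Both $p(\ff)$ and $p(\bg)$ vanish
on $Z$, so both are at most $e^{cN}\dist(z,Z)$ in modulus. By (\ref{lambda}),
$\sigma\lambda\leq e^{cN}H^{-n/2}$. As $H\geq e^{-L}/2$ on $D_b$, we get
$U\leq e^{cL}$ on $\partial D_b$.

{\it Circles around deep points.} Here we are in the meromorphic case, so
$E'\subset E$. Proposition \ref{schwarz} and (\ref{X}) give
\begin{equation}\label{deep1}
X\leq P^Ce^{N^{C_0}}H^{1/2}/[f,g].
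\end{equation}
For distinct $\alpha,\beta\in E'$ we have the identity
$$d\log\frac{x-y}{y-\beta}\wedge d\log\frac{x-\alpha}{x-\beta}
=\frac{(\alpha-\beta)\,dx\wedge dy}{(x-y)(x-\alpha)(y-\beta)}.$$
Evaluate it at $(f,g)$ on the vectors $(f',g')$ and $(\dot x,\dot y)$. On
$\partial D_b$, the two logarithmic forms are at most $cN^5/\rho_b$ on the first
vector, by Lemma \ref{jensen}. They are at most $2P^{C_1}$ on the second, by
(\ref{log}). So
$$|\nu|/H^2\leq P^C\rho_b^{-1}\,[f,g]\,[f,\alpha]\,[g,\beta].$$
We can choose $\alpha,\beta$ so that
$[f,\alpha][g,\beta]\leq\min([f,E'],[g,E'])$. Since
$\sigma^2\leq[f,E'][g,E']$, this yields
\begin{equation}\label{deep2}
X\leq P^C\,[f,g]/\rho_b.
\end{equation}
Multiply the power $7/10$ of (\ref{deep1}) by the power $3/10$ of (\ref{deep2}).
On $D_b$ we have $H\leq e^{3N}\rho_b$. So on $\partial D_b$
$$U\leq P^Ce^{N^{C_0}}(H/\rho_b)^{3/10}\leq e^{N^{C_0+1}}.$$

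{\it The maximum principle.} Consider the subharmonic function
$$W:=\log U+N^{-3}\sum_{b\in Z\cap\Delta_r}\log\frac{|z-b|}2$$
on $\Delta_r\setminus\bigcup D_b$. By the last two estimates and the choice of
the radii $\rho_b$, we have $W\leq-N^2$ on the inner boundary. Let $h$ be the
harmonic function on $\Delta_r$ with boundary values $\log H$. Then $h\leq2N$ and
$h(0)=T(rR)$. The maximum principle gives
\begin{equation}\label{upper}
W\leq C\log N-h/20\quad\mbox{on }\Delta_r\setminus\bigcup D_b.
\end{equation}

{\it A lower bound.} Put $\zeta_*:=P^{-C_1-1}$ and $z_*:=\zeta_*/R$. The point of
$Z$ nearest to $z_*$ is $0$, and $z_*$ lies in no disc $D_b$. The logarithmic
derivatives of $f_0$ and $g_0$ are at most $cN^3$ on $\Delta_{1/R}$. So $|f_0|$,
$|g_0|$ and $H$ are $\asymp1$ at $z_*$. Every fixed non-zero holomorphic germ at
$0$ has modulus at least $P^{-C}$ at $\zeta_*$. In particular
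$|u(z_*)|\geq P^{-C}$, and (\ref{log}) holds at $z_*$. It gives $\dot x=1+O(1/P)$.

If $g^o(0)=a_j\neq a_1$, then $|\dot y|\leq P^{C_1}|g-a_j|$, and
$|f'|\,|g-a_j|\leq c\zeta_*|g'|$ at $z_*$. So
$$f'\dot y-g'\dot x=-g'\,(1+O(1/P)).$$
If $g^o(0)=a_1$, then $|f'|\,|f-g|\leq c\zeta_*|(f-g)'|$ at $z_*$. So
$$f'\dot y-g'\dot x=(f-g)'\dot x+f'(\dot y-\dot x)=(f-g)'\,(1+O(1/P)).$$
In both cases $U(z_*)\geq P^{-C}$, and therefore $W(z_*)\geq-C\log N$.

Harnack's inequality for $2N-h$ gives $h(z_*)=T(rR)+O(1)$. Now (\ref{upper}) shows
that $T(rR)\leq C\log N$. This contradicts (\ref{growth}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In the meromorphic case, apply Proposition \ref{omit} with each $a_i$ in the role
of $a_1$. For almost every $a$, two distinct functions forming a pair would omit
all of $E$. This contradicts Picard's theorem.

In the entire case, fix $E_0=\{a_2,\dots,a_n\}$. By Fubini's theorem, a
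$1$-negligible set meets $\C\times\{(a_2,\dots,a_n)\}$ in a set of area zero. So
for almost every $a_1$, if $f\neq g$ form a pair, then $F:=(f-a_1,g-a_1)$ is an
entire curve in $(\C^*)^2$. Suppose that it is Zariski dense. By the theorem of
Noguchi, Winkelmann and Yamanoi \cite{NWY}, the preimage under $F$ of any finite
set has counting function at most $\delta T(r)$, for every $\delta>0$ and all $r$
outside a set of finite length. Applied to $f^{-1}(E_0)=g^{-1}(E_0)$, this
contradicts the second main theorem.

So, by Borel's theorem on sums of exponentials, $F=(c_1\phi^k,c_2\phi^l)$ with
coprime non-zero integers $k,l$ and a non-constant entire function $\phi$ without
zeros. As $\phi(\C)=\C^*$, the sets $\{t:\ a_1+c_1t^k\in E_0\}$ and
$\{t:\ a_1+c_2t^l\in E_0\}$ coincide. Counting their points gives $|k|=|l|=1$.
Thus $f=\mu\circ g$ for a M\"obius map $\mu$, other than the identity, which
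preserves $E_0$ and $\{a_1,\infty\}$. Only finitely many M\"obius maps preserve
$E_0$, and $a_1$ is either a fixed point of $\mu$ or equal to $\mu(\infty)$. This
excludes only finitely many values of $a_1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sharp}]
A uniqueness set is a unique range set. By Theorem \ref{main}, it remains to
construct, for each smaller set $E$, two distinct non-constant functions sharing
$E$ with multiplicities.

If $\#E\leq4$, some M\"obius map $\mu$ other than the identity preserves $E$. Take
a non-constant entire function $f$ omitting $\mu^{-1}(\infty)$, and
$g:=\mu\circ f$.

If $\#E=6$, let $S$ be a rational function of degree $3$ whose zeros and poles are
the points of $E$. After removing the diagonal, the curve $S(x)=S(y)$ has bidegree
$(2,2)$. Any of its components has genus at most $1$, so it is parametrized by
non-constant meromorphic functions $f\neq g$. The identity $S(f)=S(g)$ shows that
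they share $E$ with multiplicities.

If $\#E=5$, index the points modulo $5$ and let $\pi:\P^1\times\P^1\to\P^2$ be
given by $\pi(x,y)=[1:x+y:xy]$. Among the five points $\pi(a_j,a_{j+1})$, the line
$\pi(\{a_i\}\times\P^1)$ contains exactly those with $j=i-1$ and $j=i$. Any three
of the five points include two consecutive ones, so no three are collinear. Hence
they lie on a smooth conic. The preimage of this conic is a symmetric curve of
bidegree $(2,2)$ which contains no horizontal or vertical line. It meets
$\{a_i\}\times\P^1$ exactly at the two points $(a_i,a_{i\pm1})$, and therefore
transversally. A parametrization $(f,g)$ of one of its components gives the
required functions.
\end{proof}

\begin{remark}{\rm
An $i$-negligible set meets $\R^n$ in a set of measure zero. So Theorem
\ref{main} also holds for almost every real $a$, respectively for almost every
real $(a_1,\dots,a_n)$. By restriction to generic lines, the sets of Theorem
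\ref{main} are also uniqueness sets for entire, respectively meromorphic,
functions on $\C^k$.}
\end{remark}

\begin{remark}{\rm
The proof gives no explicit set of five or seven points. It also leaves open
whether the exceptional sets lie in a proper algebraic subset of $\C^n$. Absence
of M\"obius symmetry is not sufficient for meromorphic functions, however large
$n$ is: the construction used for $\#E=6$ applies to any finite union of fibres
of a rational function of degree $3$.}
\end{remark}

\end{document}
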